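# Line tension and strain-gradient plasticity from three-dimensional elasticity without diluteness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Γ-limit of the three-dimensional elastic energy of dislocations with no separation, curvature or regularity assumption on the dislocation lines. At energy $|\log\varepsilon|$ the limit is the relaxed line-tension model, and at energy $|\log\varepsilon|^2$ it is strain-gradient plasticity. The result covers anisotropic, geometrically nonlinear elasticity with mixed growth, and answers a question of Conti, Garroni and Marziani. It also covers linear elasticity with mollified cores, and the free-discontinuity model of Crismale, De Luca and Scala in three dimensions.

## 1. The result

### Setting

Throughout, $\varepsilon\to0$ along a sequence and $L=\log(1/\varepsilon)$. The body $\Omega\subset\mathbb R^3$ is a bounded, simply connected Lipschitz domain with connected boundary. Fields take values in $\mathbb R^{d\times3}$, and curl and div act on rows.

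Fix a lattice $\mathcal B\subset\mathbb R^d$. The set $\mathcal M_{\mathcal B}(\Omega)$ of dislocation measures consists of the finite divergence-free measures $\mu=b\otimes t\,\mathcal H^1\llcorner\Gamma$, where $\Gamma$ is rectifiable with tangent $t$ and $b(x)\in\mathcal B$.

Let $Q\ge0$ be a quadratic form on $\mathbb R^{d\times3}$. We assume that $Q$ is either positive definite or *elastic*, meaning that $d=3$ and its kernel is the space of skew matrices. Let $P$ be the orthogonal projection onto $V=(\ker Q)^\perp$. The prelogarithmic energy of a straight dislocation is
$$\psi(b,t)=\frac1{4\pi^2}\int_{S^2\cap t^\perp}\min_{y\in\mathbb R^d}Q\big(b\otimes(t\times\xi)+y\otimes\xi\big)\,d\mathcal H^1(\xi).\tag{1}$$
It is smooth, and $c|b|^2\le\psi\le C|b|^2$. In the elastic case the lower bound holds because the matrix in (1) is skew only if $b\parallel\xi$.

Write $\Psi(\mu;U)=\int_{\Gamma\cap U}\psi(b,t)\,d\mathcal H^1$. Its weak* relaxation $\Psi^{\rm rel}$ has the same form, with a density $\psi^{\rm rel}\le\psi$ [5]. Define the norm
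$$g(A)=\inf\Big\{\sum c_i\psi(b_i,t_i):\ A=\sum c_i\,b_i\otimes t_i,\ c_i\ge0,\ b_i\in\mathcal B,\ t_i\in S^2\Big\}.$$

We treat three models. Each has an energy $\mathcal E_\varepsilon$ and a strain $\beta_\varepsilon$.

**(N) Nonlinear elasticity** [4]. Let $d=3$ and $1<p<2$. Let $W$ be Borel, with $W(FR)=W(F)$ for $R\in SO(3)$ and $W(I+A)=Q(A)+o(|A|^2)$. Assume that $W(F)$ is comparable to $\min\{s^2,s^p\}$, where $s=\operatorname{dist}(F,SO(3))$. Set
$$\mathcal E_\varepsilon=\varepsilon^{-2}\int_\Omega W(F),\qquad \varepsilon^{-1}\operatorname{curl}F\in\mathcal M_{\mathcal B}(\Omega).$$
The strain is $\beta_\varepsilon=(F-R_\varepsilon)/\varepsilon$, for rotations $R_\varepsilon\to R$. The limit energy is then formed with $Q(\,\cdot\,R^T)$ in place of $Q$.

**(L) Linear elasticity with mollified cores** [8]. With a standard mollifier $\phi_\varepsilon$, set
$$\mathcal E_\varepsilon=\int_\Omega Q(\beta_\varepsilon)+|\mu|(\mathbb R^3),\qquad \operatorname{curl}\beta_\varepsilon=\mu*\phi_\varepsilon,\quad\mu\in\mathcal M_{\mathcal B}(\mathbb R^3).$$
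We include the core energy $|\mu|$ because mollification would otherwise erase the quantization. It does not contribute to the limit.

**(F) Free discontinuities** [10, 12]. For $u\in SBV^2(\Omega;\mathbb S^1)$, set
$$\mathcal E_\varepsilon=\frac12\int_\Omega|\nabla u|^2+\frac1\varepsilon\mathcal H^2(S_u),\qquad \beta_\varepsilon=j(u):=\frac{u\wedge\nabla u}{2\pi}.$$
Here $d=1$, $\mathcal B=\mathbb Z$ and $Q=2\pi^2|\cdot|^2$. Thus $\psi=\pi b^2$, $\psi^{\rm rel}=\pi|b|$ and $g=\pi|\cdot|$.

Let $N=N_\varepsilon$ satisfy either $N=1$ or $N\to\infty$, with $N/L\to a\in[0,\infty)$. We use the convergence
$$\frac{\beta_\varepsilon}{\sqrt{NL}}\to\eta,\qquad\frac{\operatorname{curl}\beta_\varepsilon}{N}\to\mu\qquad\text{in }\mathcal D'(\Omega).\tag{2}$$
Call $(\eta,\mu)$ *admissible* if $P\eta\in L^2(\Omega)$, $\mu$ is a finite divergence-free measure, and $\operatorname{curl}\eta=\sqrt a\,\mu$. If $N=1$ we also require $\mu\in\mathcal M_{\mathcal B}(\Omega)$. For admissible pairs put
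$$\mathcal E_0(\eta,\mu)=\int_\Omega Q(P\eta)+\begin{cases}\Psi^{\rm rel}(\mu;\Omega)&\text{if }N=1,\\[2pt] \int_\Omega g\big(\tfrac{d\mu}{d|\mu|}\big)\,d|\mu|&\text{if }N\to\infty,\end{cases}$$
and put $\mathcal E_0=\infty$ otherwise.

**Theorem 1.** *In each of the three models the following hold.*

1. *If $\mathcal E_\varepsilon\le CNL$, a subsequence satisfies (2) with an admissible limit. In (N) this requires a suitable choice of $R_\varepsilon$, and in (L) the subtraction of constants in $\ker Q$. The curls converge locally in the flat norm.*
2. *If (2) holds, then $\liminf\mathcal E_\varepsilon/(NL)\ge\mathcal E_0(\eta,\mu)$.*
3. *Every admissible pair is the limit (2) of a sequence with $\mathcal E_\varepsilon/(NL)\to\mathcal E_0(\eta,\mu)$.*

The case $N=1$ is the line-tension limit, and $N=L$ gives strain-gradient plasticity. In (N), nothing is assumed about the dislocations beyond quantization, not even a uniform bound on their length.

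### Previous results

Conti, Garroni and Ortiz [8] derived the three-dimensional line-tension limit for *dilute* dislocations. These are polygons whose edge lengths, mutual distances and angles obey lower bounds that degenerate slowly with $\varepsilon$. The nonlinear extensions [4, 17] and the lattice version [9] keep this assumption. Conti, Garroni and Marziani write that the question whether their analysis "can also be obtained without the diluteness condition in dimension three may be very difficult" [4, §1].

Separation assumptions had been removed in two dimensions [11, 18] and for dislocations confined to one slip plane [6, 7]. Strain-gradient plasticity had been derived in those same two settings [7, 16, 18]. In three dimensions, Fortuna and Garroni [14] obtained $g$ by homogenizing the line-tension energy. They announced a derivation from elasticity, but I know of no published one.

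Model (F) was analysed in the plane in [10, 12], and [10] names the lack of a ball construction as an obstacle in higher dimensions. For isotropic Ginzburg–Landau energies the three-dimensional limits are known by slicing [1, 2]. That method does not carry over directly to elasticity, because of anisotropy, frame indifference and relaxation.

### Method

The main new ingredient is Theorem 3. At each scale we take an almost shortest lattice cycle close to the given one. In most windows of scales its length barely changes, which forces it to be almost straight and not to concentrate. An entropy inequality then shows that at most scales its strands gather into isolated lines. In particular, stress-free grain boundaries can occupy only a vanishing fraction of the scales. On isolated lines, duality gives the sharp energy bound.

Selecting a scale by means of a monotone mass goes back to [6]. The entropy step is in the spirit of local entropy averages [20]. We also use ball growth [22] and the projection trick of [19].

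## 2. Preliminaries

A *cycle* is a compactly supported element of $\mathcal M_{\mathcal B}(\mathbb R^3)$. In a fixed basis $v_1,\dots,v_d$ of $\mathcal B$, it has the form $S=\sum v_l\otimes S^l$ with integral 1-cycles $S^l$. The measure $\|S\|=\sum|S^l|$ is comparable to $|S|$. For a measure $\zeta$, the symbol $|\zeta|$ without an argument also denotes its total mass.

We use slicing, the homotopy formula and the closure theorem for integral currents, together with two further facts from [13].

- $S$ is a countable sum of closed Lipschitz curves, each carrying one $v_l$, without cancellation [13, 4.2.25]. So there is an arclength parametrization $\gamma:X\to\mathbb R^3$, on a disjoint union $X$ of circles, with $\|S\|=\gamma_\#ds$.
- If $S$ lies in a ball of radius $s$, its cone is a measure $\zeta$ in that ball with $\operatorname{curl}\zeta=S$ and $|\zeta|\le Cs|S|$.

From [5, Theorems 2.1 and 3.1, Lemma 3.2] we use the following.

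- On bounded Lipschitz sets, $\Psi^{\rm rel}$ is the weak* lower semicontinuous envelope of $\Psi$ in $\mathcal M_{\mathcal B}$. Its density is subadditive in $b$, Lipschitz in $t$ with constant $C|b|$, and at most $C|b|$.
- For each cycle $S$ there are a diffeomorphism $f$, arbitrarily $C^1$-close to the identity, and a polygonal cycle arbitrarily close in mass to $f_\#S$.

The *content* of a set is the infimum of the sum of the radii over its finite covers by closed balls.

Fix a real radial $\varphi\in C_c^\infty(B_1)$ with mean zero and $\int_0^\infty\hat\varphi(s)^2\,ds/s=1$. Put $\varphi_r=r^{-3}\varphi(\cdot/r)$. For $e\in L^2(\mathbb R^3;V)$, Plancherel's theorem gives
$$\int Q(e)=\int_0^\infty E(r)\frac{dr}r,\qquad E(r):=\int Q(\varphi_r*e).\tag{3}$$
Let $Q^*$ be the Legendre transform of $Q$ on $V$.

**Lemma 2 (test stresses).** *For each $\delta>0$ there are $T\geq1$ and $C_\delta$ with the following property. Let $I$ be a segment of a line $\ell$ with direction $t$, let $b\in\mathbb R^d$, and let $0<r\le|I|/T$. Then there is a smooth field $\Phi$, supported within distance $Tr$ of $I$, such that $\operatorname{curl}\Phi\in V$, $|\nabla\Phi|\le C_\delta|b|/r$, and*
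$$\int_\ell(\varphi_r*\Phi):b\otimes t\,d\mathcal H^1-\int Q^*(\operatorname{curl}\Phi)\ge(1-\delta)\psi(b,t)|I|.$$

*Proof.* By scaling and translation, assume $r=1$ and $\ell=\mathbb Rt$. Let $A(\xi)$ be the minimizing matrix in (1), and put $\Sigma(\xi)=DQ(A(\xi))\in V$. Both are smooth and odd in $\xi$. Minimality gives $\Sigma(\xi)\xi=0$. Moreover $\Sigma:A=2Q(A)$ and $Q^*(\Sigma)=Q(A)$.

Choose a real $\chi\in C_c^\infty(0,\infty)$ with $\int(\chi-\hat\varphi)^2ds/s\le\delta/2$. Let $\sigma$ be constant in the direction $t$, with transverse Fourier transform
$$\hat\sigma(k)=-i\chi(|k|)\,\Sigma(k/|k|)/|k|,\qquad k\in t^\perp.$$
This field is real, $V$-valued, divergence-free and transversally Schwartz.

Put $\mathcal D\Upsilon=\operatorname{curl}\Upsilon$ in the definite case and $\mathcal D\Upsilon=(\operatorname{curl}\Upsilon)^T$ in the elastic case. The symbol of $\mathcal L=\operatorname{curl}\mathcal D$ shows that $\mathcal L$ preserves $V$-valued fields and that $\mathcal L^2\sigma=\Delta^2\sigma$. Hence $\sigma=\operatorname{curl}\mathcal D\Upsilon$, where $\Upsilon=\Delta^{-2}\mathcal L\sigma$ is $V$-valued and transversally Schwartz.

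Row by row we have $ik\times(-iA(k/|k|)/|k|)=b\otimes t$. So for $\Phi=\mathcal D\Upsilon$, Plancherel's theorem evaluates the left side of the claim, per unit length, as
$$\psi(b,t)\int_0^\infty(2\chi\hat\varphi-\chi^2)\frac{ds}s\ge(1-\delta/2)\psi(b,t).$$

Before applying $\mathcal D$, cut $\Upsilon$ off transversally at radius $T/2$, and longitudinally within distance $1$ of the ends of $I$. The error is at most $(o_{T\to\infty}(1)|I|+C_\delta)|b|^2$, uniformly in $t$. Since $|I|\ge T$ and $\psi\ge c|b|^2$, it suffices to take $T$ large. ∎

## 3. The coarse-graining theorem

Let $D\subset\mathbb R^3$ be bounded and open. For each $\varepsilon$, let $\mu_\varepsilon$ be a cycle and $\beta'_\varepsilon$ a measure such that, in $D$,
$$\operatorname{curl}\beta'_\varepsilon=\mu_\varepsilon,\qquad P\beta'_\varepsilon=e_\varepsilon+z_\varepsilon,\qquad e_\varepsilon\in L^2(D;V).$$
Extend $e_\varepsilon$ by zero and define $E(r)$ by (3). We make two assumptions.

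**(H1)** $|\mu_\varepsilon|(D)\le L^\alpha$ for some fixed $\alpha\ge1$.

**(H2)** For each $\delta\in(0,1/2)$ there is $c>0$ such that, for small $\varepsilon$ and all $r\in[\varepsilon^{1-\delta},\varepsilon^\delta]$, the set
$$\{x:\ B_r(x)\subset D,\ |z_\varepsilon|(B_r(x))>\varepsilon^cr^2\}$$
has content at most $\varepsilon^c$.

By the Vitali covering lemma, (H2) holds whenever $|z_\varepsilon|(D)\le\varepsilon L^\alpha$.

**Theorem 3.** *Assume (H1) and (H2). Let $U\Subset D$, let $\delta>0$ be small, and put $\mathcal I_\varepsilon=L^{-1}\int_0^{\varepsilon^\delta}E(r)\,dr/r$. For all small $\varepsilon$ there is a cycle $G+H$, where $G$ is a finite sum of disjoint segments with multiplicities in $\mathcal B$, such that*
$$\mu_\varepsilon-G-H=\operatorname{curl}\zeta,\qquad|\zeta|\to0,$$
$$\Psi(G;\mathbb R^3)\le(1+C\delta)\mathcal I_\varepsilon,\qquad|H|(U)\le C\delta(1+\mathcal I_\varepsilon).$$
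*The constant $C$ depends only on $Q$ and $\mathcal B$.*

*Proof.* We drop the index $\varepsilon$. Take $T$ from Lemma 2, then a large integer $n=n(\delta)$, and put $\kappa=(n+1)^{-8}$. Finally, $\varepsilon$ is small depending on all the data. Means over scales refer to the measure $dr/r$.

**Step 1. A window in which the length is stable.** Put $M=L^{\alpha+1}$, $J=\lfloor L^{1/4}\rfloor$ and $d_0=\operatorname{dist}(U,\partial D)/3$. For $0\le j\le J$ define
$$r_j=\varepsilon^{1-\delta-(1-2\delta)j/J},\qquad\rho_j=M^{6(j-J-1)},\qquad U_j=\{\operatorname{dist}(\cdot,U)<d_0(2-j/J)\}.$$
All the $r_j$ and $\rho_j$ are much smaller than the gap $d_0/J$ between consecutive domains.

Let $\mathcal A_j$ be the set of cycles $S$ that have a representation
$$\mu-S=\operatorname{curl}\Big(\zeta_0+\sum_{i\ge1}\zeta_i\Big),\qquad|\zeta_0|\le r_j,\quad\sum_{i\ge1}s_i\le\rho_j,\quad\sum_{i\ge1}\frac{|\zeta_i|}{s_i}\le jM^2.\tag{4}$$
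Here the sum is finite, and for $i\ge1$ the measure $\zeta_i$ is supported in a ball of radius $s_i$. The classes $\mathcal A_j$ increase with $j$ and contain $\mu$. The measures in (4) have total mass at most $\varepsilon^\delta+M^{-3}$, which tends to zero.

The numbers
$$m_j=1+\inf_{S\in\mathcal A_j}\|S\|(U_j)$$
are nonincreasing and lie in $[1,M]$. Thus $m_{j+1}\ge(1-\kappa)m_j$ for all but $\kappa^{-1}\log M=o(J)$ indices. Each window $[r_j,r_{j+1}]$ has logarithmic length $(1-2\delta)L/J$. We can therefore fix $j$ such that
$$m_{j+1}\ge(1-\kappa)m_j,\qquad\operatorname*{mean}_{[r_j,r_{j+1}]}E\le(1+3\delta)\mathcal I.\tag{5}$$

Put $m=m_j$. Choose $S\in\mathcal A_j$, with a representation (4), such that $\lambda=\|S\|$ satisfies $1+\lambda(U_j)\le(1+\kappa)m$. Then $\lambda(U_j)\le2m$, and
$$\|S'\|(U_{j+1})\ge\lambda(U_j)-2\kappa m\qquad\text{for all }S'\in\mathcal A_{j+1}.\tag{6}$$
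Taking $S'=S$ gives $\lambda(U_j\setminus U_{j+1})\le2\kappa m$.

**Step 2. $S$ does not concentrate.** We claim that
$$\lambda(Z)\le5\kappa m\quad\text{for every Borel }Z\subset U_{j+1}\text{ of content at most }M^5\rho_j.\tag{7}$$

Cover $Z$ by finitely many balls that meet it and have total radius at most $2M^5\rho_j$. Let the radii grow like $e^\tau$ for $0\le\tau\le1/\kappa$. Whenever two balls meet, replace them by one containing both, with radius at most the sum of their radii. The total radius stays below $2e^{1/\kappa}M^5\rho_j\le\rho_{j+1}/2$, so all the balls stay in $U_j$.

Let $k(B)$ be the number of points of $\partial(S\llcorner B)$, counted with multiplicity and summed over the components $S^l$. The annuli swept out by the balls are disjoint, so slicing gives
$$\int_0^{1/\kappa}\sum_Br(B)k(B)\,d\tau\le2m.$$
Pick a generic time at which the sum is at most $3\kappa m$. In each ball, replace $S\llcorner B$ by the cone over its boundary, and call the result $S'$.

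The difference $S-S'$ is a sum of cycles supported in these balls, of total length at most $3m$. Filling them by cones shows that $S'\in\mathcal A_{j+1}$, since $Cm\le M^2$. Also
$$\|S'\|(U_{j+1})\le\lambda(U_j)-\lambda(Z)+3\kappa m.$$
Now (6) gives (7).

**Step 3. $S$ is almost straight.** Parametrize $S$ by $\gamma:X\to\mathbb R^3$, and put $h_*=r_{j+1}/M^2$. Cut each loop of length at least $h_*$ into arcs with lengths in $[h_*,2h_*]$. Regard each shorter loop as one arc with zero chord.

Replace every arc that meets $U_{j+1}$ by its chord. These arcs lie in $U_j$, and the change is the curl of a measure of mass at most $Ch_*m\le r_{j+1}/2$. Hence (6) applies, and gives
$$\sum(\text{arc length}-\text{chord length})\le2\kappa m.$$
In particular, the short loops among these arcs have total length at most $2\kappa m$.

Let $t$ be the unit direction of the chord, chosen arbitrarily for a zero chord. On each arc, $\int|\gamma'-t|^2$ equals twice the difference between the two lengths. Call $s\in\gamma^{-1}(U_{j+1})$ *straight* if its loop has length at least $h_*$ and
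$$|\gamma(s+u)-\gamma(s)-ut|\le\frac{|u|}{(n+1)^2}\qquad\text{for }|u|\le h_*/M.\tag{8}$$
Apply the weak $L^1$ maximal inequality to $|\gamma'-t|^2$, and discard the points within $h_*/M$ of the end of an arc. This shows that the non-straight points of $\gamma^{-1}(U_j)$ have measure at most $Cn^{-4}m$.

For straight $s$, write $\ell_s=\gamma(s)+\mathbb Rt$.

**Step 4. At most scales, nearby strands follow a single line.** Put $K=1/\rho_0$ and $\mathcal W=[Mr_j,\,r_{j+1}/M^3]$. Define
$$\theta(s,h)=\frac{\lambda(B_h(\gamma(s)))}h,\qquad f(\theta)=\min\{\log_+\theta,\log K\}.$$
If $s$ is straight and $\theta(s,h)\le K$, let $\omega(s,h)$ be the fraction of $\lambda(B_h(\gamma(s)))$ lying farther than $h/n$ from $\ell_s$. Otherwise put $\omega(s,h)=0$.

For $h\in\mathcal W$ and $1\le i\le n$, set
$$h'=\frac h{n+1},\qquad u_i=\frac{(2i-1-n)h}{n},\qquad\theta_i=\theta(s+u_i,h').$$
We claim that for every $s\in X$,
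$$\omega(s,h)\le f(\theta(s,h))-\frac1n\sum_if(\theta_i)+\frac1n+\log(n+1)\,1_{\{s\text{ not straight}\}}.\tag{9}$$

Since $\gamma$ is 1-Lipschitz, the open balls $B_{h'}(\gamma(s+u_i))$ lie in $B_h(\gamma(s))$. So $\theta_i\le(n+1)\theta(s,h)$, which proves (9) when $s$ is not straight.

If $s$ is straight, (8) shows that these balls are disjoint and lie within $h/n$ of $\ell_s$. Hence
$$\frac1n\sum_i\theta_i\le\Big(1+\frac1n\Big)(1-\omega(s,h))\,\theta(s,h).$$
All these densities are at least $1$, because the loop is long. The function $f$ is concave on $[1,\infty)$, so Jensen's inequality gives (9) when $\theta(s,h)\le K$. When $\theta(s,h)>K$, (9) is immediate.

Take a cutoff $0\le\chi\le1$ that equals $1$ on $U_{j+1}$, is supported within $d_0/(2J)$ of that set, and has $|\nabla\chi|\le CJ/d_0$. Define
$$\operatorname{Ent}(h)=\int_X\chi(\gamma(s))f(\theta(s,h))\,ds\in[0,2m\log K].$$
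Multiply (9) by $\chi(\gamma(s))$ and integrate. Arclength is invariant under the shifts by $u_i$, and shifting the cutoff costs $O(Jhm\log K)=o(m)$. Therefore
$$\int_X\omega(s,h)\,ds\le\operatorname{Ent}(h)-\operatorname{Ent}\big(h/(n+1)\big)+Cm/n.$$

Now average over $\mathcal W$. The entropy terms telescope. Their mean is $o(m)$, because $\log K=O(L^{1/4}\log L)$ while $\mathcal W$ has logarithmic length of order $L^{3/4}$.

Put $r=\delta^2h/T$. As $h$ runs through $\mathcal W$, the scale $r$ runs through all but a vanishing fraction of $[r_j,r_{j+1}]$. By (5) and Markov's inequality, we can fix $h\in\mathcal W$ with
$$\int_X\omega(s,h)\,ds\le\frac{Cm}{\delta n},\qquad E(r)\le(1+C\delta)\mathcal I.\tag{10}$$

**Step 5. Good cubes and their Burgers vectors.** Let $Z$ consist of the points $x\in U_{j+1}$ for which at least one of the following holds:

- $\lambda(B_h(x))>Kh$;
- $|z|(B_h(x))>\varepsilon^ch^2$;
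- $B_h(x)$ meets a ball from (4) of radius $s_i>h/M^4$.

These three sets have content at most $Cm/K$, $\varepsilon^c$ and $2M^4\rho_j$ respectively. The sum is at most $M^5\rho_j$, so (7) applies to $Z$.

Let $\zeta'=\zeta_0+\sum_{s_i\le h/M^4}\zeta_i$. By (4), $|\zeta'|\le2h/M$. The Besicovitch covering theorem then shows that
$$|\zeta'|(B_h(x))\le\frac hn\lambda(B_h(x))\tag{11}$$
outside a set of $\lambda$-measure at most $Cn/M$.

Call a straight point $s$ *good* if $\gamma(s)\notin Z$, (11) holds at $\gamma(s)$, and $\omega(s,h)\le n^{-1/2}$. By Step 3, (7) and (10), the other points of $\gamma^{-1}(U_j)$ have measure at most $\delta m$, provided $n$ is large.

Take a grid of cubes of side $h/10$. Translate it so that the part of $U_j$ within $2\delta h$ of the faces has $\lambda$-measure at most $C\delta m$. Call an open cube $q$ *good* if it contains $x_q=\gamma(s_q)$ for some good $s_q$, and fix one such point.

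Write $\ell_q=\ell_{s_q}$, with direction $t_q$ and orthogonal projection $\pi$. Put $\lambda_q=\lambda(B_h(x_q))\ge h$. Bounded overlap gives $\sum_q\lambda_q\le Cm$.

Use coordinates $y=x_q+ut_q+y^\perp$. Project the restriction of $S$ to the tube $\{|u|<h/2,\ |y^\perp|\le h/n\}$ onto $\ell_q$. The resulting current has a multiplicity $b(u)\in\mathcal B$.

Let $\chi_0(y^\perp)$ be a cutoff at scale $h$, equal to $1$ for $|y^\perp|\le h/4$ and to $0$ for $|y^\perp|\ge h/2$. Test $\operatorname{div}S=0$ with $\chi_0\,v(u)$, where $v\in C_c^1(-h/2,h/2)$. The mass off the tube is at most $n^{-1/2}\lambda_q$, so
$$\Big|\int b\,v'\,du\Big|\le Cn^{-1/2}\lambda_q\|v'\|_\infty.$$
By duality, $b$ is within $Cn^{-1/2}\lambda_q$ of its mean $\bar b$ in $L^1$. Let $b_q$ be a lattice point nearest to $\bar b$. Since $|b(u)-b_q|\le2|b(u)-\bar b|$, we get
$$\int_{-h/2}^{h/2}|b-b_q|\,du\le Cn^{-1/2}\lambda_q,\qquad h|b_q|\le C\lambda_q.\tag{12}$$

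We next show that, for $\Phi\in C_c^\infty(q)$ with $\operatorname{curl}\Phi\in V$,
$$\Big|\int e:\operatorname{curl}\Phi-\int_{\ell_q}\Phi:b_q\otimes t_q\,d\mathcal H^1\Big|\le Cn^{-1/2}\lambda_q\,h\|\nabla\Phi\|_\infty.\tag{13}$$
The large balls of (4) miss $q$, so
$$\int e:\operatorname{curl}\Phi=\langle S,\Phi\rangle+\langle\zeta'-z,\operatorname{curl}\Phi\rangle.$$
The last term obeys the required bound, by (11) and because $x_q\notin Z$.

For the first term put $w(y)=\chi_0(y^\perp)\Phi(\pi y)y^\perp$. Then $\langle S,\Phi\rangle=\langle S,\Phi-\nabla w\rangle$. The field $\Phi-\nabla w$ is bounded by $Ch\|\nabla\Phi\|_\infty$. On the tube it equals
$$(\Phi(\pi y)t_q)\otimes t_q+O(h\|\nabla\Phi\|_\infty/n).$$
The bound on the mass off the tube, together with (12), now gives (13).

**Step 6. The sharp energy bound.** Let $I_q$ be the part of $\ell_q\cap q$ at distance at least $\delta h$ from $\partial q$. Call a good cube *active* if $|b_q||I_q|\ge\delta\lambda_q$, and define
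$$G=\sum_{q\text{ active}}b_q\otimes t_q\,\mathcal H^1\llcorner I_q.$$

In an active cube, (12) gives $|I_q|\ge\delta h/C\ge Tr$. Take $\Phi$ from Lemma 2. Since $(T+1)r<\delta h$, we may apply (13) to $\varphi_r*\Phi$. Young's inequality then gives
$$\begin{aligned}\int_qQ(\varphi_r*e)&\ge\int e:\operatorname{curl}(\varphi_r*\Phi)-\int Q^*(\operatorname{curl}\Phi)\\&\ge(1-\delta)\psi(b_q,t_q)|I_q|-C_\delta n^{-1/2}|b_q|\lambda_q\\&\ge(1-2\delta)\psi(b_q,t_q)|I_q|.\end{aligned}$$
The last line uses activity, $\psi\ge c|b|^2$, and that $n$ is large. Summing and using (10), we obtain $\Psi(G;\mathbb R^3)\le(1+C\delta)\mathcal I$.

**Step 7. Closing up the segments.** For a good cube with $I_q\ne\emptyset$, let $\mathcal T_q=\{y:\pi y\in I_q,\ |y^\perp|\le h/n\}$. In such a cube define
$$\Pi(y)=y-\Big(1-\frac nh\operatorname{dist}(y,\mathcal T_q)\Big)_+y^\perp,$$
and put $\Pi(y)=y$ elsewhere. This map has an absolute Lipschitz bound, maps each cube into itself, and equals $\pi$ on $\mathcal T_q$.

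Let $S'=\Pi_\#S$ and $H=S'-G$. By the homotopy formula, $S-S'$ is the curl of a measure of mass at most $Chm\le r_{j+1}/2$. So $S'\in\mathcal A_{j+1}$, which proves the first assertion of the theorem.

Each point of $U_j\setminus\bigcup\mathcal T_q$ lies within $2\delta h$ of a face, or in a cube that is not good, or in a good cube farther than $h/n$ from $\ell_q$. These points have total $\lambda$-measure at most $C\delta m$. With (12) and the definition of activity, it follows that
$$|H|(U_{j+1})\le C\delta m+\sum_q(Cn^{-1/2}+\delta)\lambda_q\le C\delta m.$$

Finally, (5) and the bound $\psi(b,t)\ge c|b|$ on $\mathcal B$ give
$$m\le2m_{j+1}\le2+2\|S'\|(U_{j+1})\le2+C\Psi(G;\mathbb R^3)+C\delta m.$$
For small $\delta$ the last term is absorbed. Hence $m\le C(1+\mathcal I)$, which completes the proof. ∎

## 4. Compactness and the lower bound

Let $\Xi_s$ be the flow of a smooth vector field pointing transversally into $\Omega$. The domains $D=\Xi_s(\Omega)\Subset\Omega$ exhaust $\Omega$ as $s\downarrow0$. Each is simply connected and has connected exterior. This has two consequences, which hold for $D=\Omega$ as well.

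**(E)** A dislocation measure defined near $\bar D$ agrees near $\bar D$ with a cycle. Cut it along a generic level set of $\operatorname{dist}(\cdot,D)$, and join the finitely many endpoints outside $\bar D$.

**(P)** If $\beta\in L^p(D;\mathbb R^3)$ and $\operatorname{curl}\beta$ is the restriction of an integer cycle, then $\beta=j(u)$ for some $u\in W^{1,p}(D;\mathbb S^1)$. Indeed, $\beta$ minus the cone of the cycle is the derivative of some $f\in SBV(D)$ with integer jumps. Take $u=e^{2\pi if}$.

The next lemma supplies (H1) in models (N) and (F).

**Lemma 4.** *Let $D\Subset D'$, $1<p<2$, $A\ge1$ and $u\in SBV(D';\mathbb S^1)$. Put*
$$\mathcal K=\varepsilon^{-2}\int_{\{\varepsilon|\nabla u|>A\}}|\varepsilon\nabla u|^p+\varepsilon^{-1}\mathcal H^2(S_u).$$
*For small $\varepsilon$ there is a measure $\zeta$ on $D$ such that $\mu'=\operatorname{curl}(j(u)+\zeta)$ belongs to $\mathcal M_{\mathbb Z}(D)$ and*
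$$|\mu'|+\varepsilon^{-1}|\zeta|\le C\mathcal K.$$
*If $u\in W^{1,p}$, then $\zeta$ is a function and $|\{\zeta\ne0\}|+\int|\varepsilon\zeta|^p\le C\varepsilon^2\mathcal K$.*

*Proof.* We have $|Du|\le A\varepsilon^{-1}dx+\sigma$, where $\sigma\ge0$ has mass at most $C\varepsilon\mathcal K$. Let $v$ be the mollification of $u$ at radius $\varepsilon/(100A)$. Then $|\nabla v|\le C/\varepsilon$. Integrating $Du$ along segments gives
$$\int_D(|u-v|-1/100)_+\le C\varepsilon^2\mathcal K.$$
So $Y=\{x\in D:|u-v|>1/10\}$ has volume at most $C\varepsilon^2\mathcal K$. It contains $\{|v|<1/2\}$ up to a null set.

By the coarea formula and Fubini's theorem, $v$ has a regular value $y$ with $|y|<1/10$ such that
$$\mathcal H^1(\{v=y\})\le C\varepsilon^{-2}|Y|,\qquad\int_Y|v-y|^{-p}\le C|Y|.$$
Put $w=(v-y)/|v-y|$. Then $\operatorname{curl}j(w)$ is the oriented curve $\{v=y\}$, and $\int_Y|\varepsilon\nabla w|^p\le C|Y|$.

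Choose a smooth $\vartheta:\mathbb S^1\to\mathbb R$ that equals $\arg/(2\pi)$ on the right half-circle. Set
$$\zeta=j(w)-j(u)+D\big(\vartheta(u\bar w)\big).$$
Off $Y$, the product $u\bar w$ lies in that half-circle, so the absolutely continuous part of $\zeta$ vanishes there. On $Y$ it is at most $C(|\nabla u|+|\nabla w|)$. The singular part is at most $C\mathcal H^2\llcorner S_u$. All the claims follow. ∎

**Proposition 5.** *Suppose $\mathcal E_\varepsilon\le CNL$. On each $D=\Xi_s(\Omega)$ there are fields satisfying the hypotheses of Theorem 3, with*
$$|\beta'_\varepsilon-\beta_\varepsilon|(D)+|z_\varepsilon|(D)\to0,\qquad\int_DQ(e_\varepsilon)\le(1+o(1))\mathcal E_\varepsilon.\tag{14}$$
*In (N) this holds after the choice of rotations and coordinates made in the proof.*

*Proof.* Note that $\mathcal E_\varepsilon\le CL^2$. We work on slightly larger domains when necessary, and use (E) to obtain cycles.

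*Models (L) and (F).* There is a measure $\zeta$ such that $\operatorname{curl}(\beta_\varepsilon+\zeta)$ is a dislocation measure of mass at most $CL^2$, and $|\zeta|\le C\varepsilon L^2$. In (L) this follows from the homotopy formula for translations, and in (F) from Lemma 4. Take $\beta'=\beta_\varepsilon+\zeta$, $e=P\beta_\varepsilon$ and $z=P\zeta$.

*Model (N).* Apply (P) and Lemma 4 to each lattice component of $F/\varepsilon$. For a large fixed $A$, the growth of $W$ gives $\mathcal K\le C\mathcal E_\varepsilon$. We obtain $F'=F+\varepsilon\zeta$ with $\operatorname{curl}F'=\varepsilon\mu'$. With $Y=\{\zeta\neq0\}$, the measure
$$\nu=|\mu'|+\varepsilon^{-2}\big(W(F')+1_Y\big)\,dx$$
has mass at most $CL^2$. This gives (H1).

Fix $1<q<\min\{p,3/2\}$. On each ball $B_s$ there is a rotation $R_s$ with
$$\|F'-R_s\|_{L^q(B_s)}\le C\|\operatorname{dist}(F',SO(3))\|_{L^q(B_s)}+Cs^{3/q-2}|\operatorname{curl}F'|(B_s).$$
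To see this, remove the curl with the homotopy operator of [21], whose kernel is $O(|x-y|^{-2})$. Then apply the $L^q$ rigidity estimate for gradients [3, 15]. If $K\ge1$, $s\ge K\varepsilon$ and $\nu(B_s)\le Ks$, it follows that
$$s^{-3}\int_{B_s}|F'-R_s|^q\le C(K\varepsilon/s)^q.\tag{15}$$
Chaining balls of fixed size shows that, near $\bar D$, the field $F'$ is within $C\varepsilon L^2$ of a single rotation in $L^q$.

Fix $\phi_0\in C_c^\infty(\Omega)$ with integral one and support in all the domains used, and put $\bar F=\int\phi_0F$. For part 1 of Theorem 1, let $R_\varepsilon$ be the polar factor of $\bar F$, and pass to a subsequence with $R_\varepsilon\to R$. For part 2 the rotations are given, and (2) implies $|\bar F-R_\varepsilon|\le C\varepsilon L$. In both cases $\|F'-R_\varepsilon\|_{L^q}\le C\varepsilon L^2$ near $\bar D$.

Replace $F(x)$ by $F(R_\varepsilon^Tx)R_\varepsilon^T$. This preserves the energy and the Burgers vectors. The rotated domains eventually contain any compact subset of $R\Omega$. Since all assertions are local, we may assume $R_\varepsilon=I$.

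Put $\beta'=(F'-I)/\varepsilon$. Define $e=(\sqrt{FF^T}-I)/\varepsilon$ on $\{|F-I|\le1/L\}\setminus Y$, and $e=0$ elsewhere. Frame indifference and the expansion of $W$ give the energy inequality in (14). Taylor expansion on that set, and a direct bound off it, show that $z=P\beta'-e$ satisfies
$$|z|\le C\varepsilon^{-1}\big(L|F'-I|^q+1_Y\big).$$
In particular $|z|(D)\to0$.

To prove (H2), put $K=\varepsilon^{-2c}$. By the Vitali lemma, outside a set of content $CL^2/K\le\varepsilon^c$ we have $\nu(B_s(x))\le Ks$ for all $s\ge r$. At such a point, (15) gives $|R_s-R_{2s}|\le CK\varepsilon/s$. Summing over dyadic radii up to a fixed size gives $|R_r-I|\le CK\varepsilon/r$. Hence
$$r^{-2}|z|(B_r(x))\le CLK^q(\varepsilon/r)^{q-1}+CK\varepsilon/r.$$
For $r\ge\varepsilon^{1-\delta}$ this is at most $\varepsilon^c$, if $c$ is small compared with $\delta(q-1)$. ∎

**Proof of Theorem 1, part 1.** Apply Theorem 3 on $U\Subset D$ with a fixed $\delta$. By (3) and (14), $\mathcal I_\varepsilon\le CN$. So $(G+H)/N$ has bounded mass in $U$, with an asymptotic bound independent of $U$. It differs from $\operatorname{curl}\beta_\varepsilon/N$ by the curl of a measure whose mass tends to zero.

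A diagonal subsequence therefore converges locally in the flat norm to a finite divergence-free measure $\mu$. If $N=1$, the closure theorem gives $\mu\in\mathcal M_{\mathcal B}(\Omega)$.

The fields $e_\varepsilon/\sqrt{NL}$ are bounded in $L^2$. By (14), a subsequence of $P\beta_\varepsilon/\sqrt{NL}$ converges in $\mathcal D'$ to a field in $L^2(\Omega)$. In the elastic case we also use the identity
$$\partial_k\beta_{ij}=\partial_k(P\beta)_{ij}+\partial_j(P\beta)_{ik}-\partial_i(P\beta)_{jk}+(\text{terms linear in }\operatorname{curl}\beta).\tag{16}$$
It shows that $\beta_\varepsilon/\sqrt{NL}$ converges after subtracting skew constants. In (N) no subtraction is needed, because $\bar FR_\varepsilon^T$ is symmetric. The relation $\operatorname{curl}\eta=\sqrt a\,\mu$ follows from (2). ∎

**Proof of Theorem 1, part 2.** We may assume $\mathcal E_\varepsilon\le CNL$, so the limit is admissible. For fixed $r_*>0$ and small $\varepsilon$, (3) and (14) give
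$$(1+o(1))\frac{\mathcal E_\varepsilon}{NL}\ge\frac{\mathcal I_\varepsilon}N+\frac1{NL}\int_{r_*}^\infty E(r)\frac{dr}r.$$
The last term is a continuous nonnegative quadratic form in $e_\varepsilon/\sqrt{NL}$, and these fields converge weakly in $L^2$ to $1_DP\eta$. Taking the lower limit and then $r_*\to0$, this term contributes at least $\int_DQ(P\eta)$.

Let $U\Subset D$ be Lipschitz. By subadditivity and linear growth, both $\Psi^{\rm rel}(G+H;U)$ and $\int_Ug(G+H)$ are at most
$$\Psi(G;\mathbb R^3)+C|H|(U)\le(1+C\delta)\mathcal I_\varepsilon+C\delta.$$
Divide by $N$. Use lower semicontinuity of $\Psi^{\rm rel}$ if $N=1$, and of the convex functional $\int g$ if $N\to\infty$. Finally let $\delta\to0$ and $U,D\uparrow\Omega$. ∎

## 5. Recovery sequences

In (N) we rotate coordinates so that $R=I$. All approximations below converge weakly* as measures, and hence in $H^{-2}(\Omega)$, so diagonal arguments are available.

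For a compactly supported divergence-free measure $S$, let $\beta_S$ be the decaying solution of
$$\operatorname{curl}\beta_S=S,\qquad\operatorname{div}DQ(\beta_S)=0.$$
It is the convolution of $S$ with a smooth $(-2)$-homogeneous kernel. See [4, §2]; the same Fourier construction applies when $Q$ is definite.

The field of a straight line is $(-1)$-homogeneous, with transverse Fourier transform $-iA(k/|k|)/|k|$. Its energy per unit length between radii $\varepsilon$ and $1$ is $L\psi(b,t)$. This follows by applying Plancherel's theorem to its convolution with $\phi_\varepsilon-\phi_1$ and comparing the coefficients of $L$. In particular, (1) is the density used in [4, 8].

For a polygonal cycle $S$, put $d_S=\operatorname{dist}(\cdot,\operatorname{spt}S)$. For every compact $O$,
$$|\beta_S|\le\frac{C_S}{d_S},\qquad\int_{O\cap\{d_S>\varepsilon\}}Q(\beta_S)\le L\,\Psi(S;O)+o(L).\tag{17}$$
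Indeed, in a thin double cone around each edge, $\beta_S$ differs from the straight-line field by at most $C/\operatorname{dist}(\cdot,\text{vertices})$. Outside these cones $\beta_S$ itself obeys that bound, which is locally square integrable.

### Reduction to polygons

We claim it suffices to reach the energy
$$\int_\Omega Q(\eta)+\frac{\Psi(S;O)}n\quad\text{for pairs}\quad\mu=\frac{\rho*S}n,\quad\eta=\frac{\sqrt a}n\,\rho*\beta_S+\nabla w.\tag{18}$$
Here $S$ is a polygonal cycle, $w$ is smooth, and $O$ is a compact neighbourhood of $\bar\Omega-\operatorname{spt}\rho$. If $N=1$, then $n=1$ and $\rho$ is the Dirac mass at $0$. If $N\to\infty$, then $n$ is a positive integer and $\rho$ is a mollifier.

First we extend a given admissible pair to $\Xi_s^{-1}(\Omega)\Supset\Omega$, changing its energy by $o(1)$ as $s\to0$.

- If $a=0$, push $\mu$ forward by $\Xi_s^{-1}$. By Korn's inequality, $\eta$ is the gradient of an $H^1$ map, which we approximate by smooth maps.
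- If $a>0$, replace $\eta$ by $(\eta\circ\Xi_s)D\Xi_s$, multiplied on the left by $D\Xi_s^T$ in the elastic case. Then define $\mu=\operatorname{curl}\eta/\sqrt a$. This differs from the push-forward by $o(1)$ in mass, because $\eta\in L^1(\Omega)$. In the elastic case that integrability follows from (16) and the Lions–Nečas lemma, since $D\eta\in W^{-1,q}(\Omega)$ for $1<q<3/2$.

*The case $N=1$.* By the relaxation theorem and (E), it suffices to approximate a cycle while nearly preserving its unrelaxed energy near $\bar\Omega$. Put
$$\tilde\psi(b,t)=\min\Big\{\sum\psi(b_i,t):\ \sum b_i=b,\ b_i\in\mathcal B\Big\}\le\psi(b,t).$$
This density is subadditive, at most $C|b|$, and Lipschitz in $t$ with constant $C|b|$. So the polygonal approximation of Section 2 nearly preserves the $\tilde\psi$-energy. Splitting each edge into slightly bent copies with the optimal multiplicities $b_i$ gives (18).

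*The case $N\to\infty$.* We give a short probabilistic version of the homogenization in [14]. Mollify the pair. Near $\bar\Omega$, the field $\mu$ is the curl of a smooth potential, because the exterior is connected. Cutting off the potential, we may assume $\mu\in C_c^\infty(\mathbb R^3)$. Then $\eta=\sqrt a\,\beta_\mu+\nabla w$ near $\bar\Omega$.

Given $\delta>0$, write $\mu$ as a finite sum
$$\mu=\sum f_i\,b_i\otimes t_i,\qquad f_i\in C_c^\infty,\qquad\sum|f_i|\psi(b_i,t_i)\le g(\mu)+\delta.$$
To do so, freeze $\mu$ on a fine partition of unity, use the definition of $g$, and expand the small remainder in a fixed basis of tensors $b\otimes t$.

Apply the layer-cake formula to $f_i$ on lines parallel to $t_i$. This represents $\mu$ as an integral of segments carrying $\pm b_i\otimes t_i$, against a positive measure of finite mass $Z$. Draw $\lfloor Zn\rfloor$ segments independently from the normalized measure. Almost surely no two overlap. By the law of large numbers, their sum $S'_n$ satisfies
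$$S'_n/n\overset*\rightharpoonup\mu,\qquad\limsup\Psi(S_n';O)/n\le\int_O(g(\mu)+\delta).$$

In each lattice component there are equally many positive and negative endpoints, $O(n)$ in all. Their signed counting measure divided by $n$ tends weakly to zero, because $\operatorname{div}\mu=0$. By Kantorovich duality and Birkhoff's theorem, they can be matched by segments of total length $o(n)$.

Add these segments, bent slightly to avoid overlaps. This gives polygonal cycles $S_n$ with the same two limiting properties. Letting $n\to\infty$, and then shrinking $\rho$, $O$ and $\delta$, proves the reduction to (18).

### Construction

Fix the data in (18); constants may now depend on them. Put $k=\lfloor N/n\rfloor$, and let $y_1,\dots,y_k$ be independent with law $\rho$. Define
$$B_\varepsilon=\sum_{i=1}^k\beta_S(\cdot-y_i)+\sqrt{NL}\,\nabla w.$$
Its curl is a cycle. By the law of large numbers, (2) holds for $B_\varepsilon$ in probability.

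Let $B^o_\varepsilon$ be the same field with $\beta_S$ replaced by $\beta^o=\beta_S1_{\{d_S>\varepsilon L^2\}}$. If $N\to\infty$, independence gives
$$\mathbb E\int_\Omega Q(B_\varepsilon^o)\le\int_\Omega Q\big(k\,\rho*\beta^o+\sqrt{NL}\,\nabla w\big)+k\int_OQ(\beta^o).$$
If $N=1$, expand the square directly; the cross term is $O(\sqrt L)$. In both cases (17) yields
$$\limsup\frac1{NL}\,\mathbb E\int_\Omega Q(B^o_\varepsilon)\le\int_\Omega Q(\eta)+\frac{\Psi(S;O)}n.\tag{19}$$
The same bound holds on the $\varepsilon$-neighbourhood of $\Omega$. Similarly $\mathbb E\int_\Omega|B_\varepsilon^o|^2\le CNL$, and $\varepsilon\|B^o_\varepsilon\|_{L^\infty(\Omega)}\le C/L$. It remains to estimate the cores.

**Model (N).** Take $F=I+\varepsilon B_\varepsilon$, and put $\Theta(s)=(1+s^2)^{p/2}-1$. For each $\delta>0$, all sufficiently small $A$, and all $A'$,
$$W(I+A+A')\le(1+\delta)Q(A)+\delta|A|^2+C_\delta\Theta(|A'|).$$
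This follows from the expansion of $W$ when $A'$ is small, and from its growth otherwise. We apply it with $A=\varepsilon B^o_\varepsilon$.

Since $\Theta''\le2$, we have $\Theta(s+s')\le\Theta(s)+\Theta(s')+2ss'$. The function $\chi=d_S^{-1}1_{\{d_S\le\varepsilon L^2\}}$ satisfies $\|\chi\|_1\le C\varepsilon L^2$. Because $p<2$, it also satisfies $\varepsilon^{-2}\int\Theta(\varepsilon\chi)\le C\log L$. Hence
$$\varepsilon^{-2}\,\mathbb E\int\Theta\big(\varepsilon|B_\varepsilon-B^o_\varepsilon|\big)\le Ck\log L+Ck(k-1)\varepsilon^2L^4=o(NL).$$

**Models (L) and (F).** In (L), take $\beta_\varepsilon=B_\varepsilon*\phi_\varepsilon$, and use Jensen's inequality for the outer part. In (F), take $u$ with $j(u)=B_\varepsilon$ by (P), and reset $u=1$ on the $\varepsilon$-neighbourhoods of the $k$ polygons. Neither operation changes the limits in (2).

The core energy in (L) and the jump energy in (F) are $O(k)$. In both models the inner part of the strain is bounded by
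$$C\sum_i\tilde\chi(\cdot-y_i),\qquad\tilde\chi=(d_S+\varepsilon)^{-1}1_{\{d_S\le2\varepsilon L^2\}}.$$
Its expected squared $L^2$ norm is again at most $Ck\log L+Ck(k-1)\varepsilon^2L^4=o(NL)$.

Thus in every model, $\limsup\mathbb E\,\mathcal E_\varepsilon/(NL)$ is at most the right side of (19). By Markov's inequality, $\mathcal E_\varepsilon\le(1+\delta)\mathbb E\,\mathcal E_\varepsilon$ with probability at least $\delta/(1+\delta)$. Since (2) holds in probability, we can choose realizations satisfying both conditions. A diagonal argument, together with part 2, proves part 3 of Theorem 1. ∎
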